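\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Obstructions for the prescribed mean curvature problem]{Obstructions in dimensions $n\ge4$ for the prescribed boundary mean curvature problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact Riemannian manifold with boundary of positive conformal type, the boundary mean curvature of a scalar flat conformal metric must be positive somewhere. By a theorem of Escobar, in dimension three this is the only restriction, unless the manifold is conformal to the ball. We find all the manifolds of dimension $n\ge4$ with the same property: they are exactly the four-manifolds whose boundary has no umbilic point. If $n\ge5$, on every manifold we exhibit a smooth \emph{positive} function which is not the mean curvature of any scalar flat conformal metric. No symmetry of the manifold and no bound on the energy of the solutions is assumed.
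\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\ge3$ with non-empty boundary. We are interested in the following problem: \emph{which smooth functions $H$ on $\de M$ are the mean curvature of a scalar flat metric conformal to $g$?}

If the new metric is written as $u^{4/(n-2)}g$, one is looking for a positive solution of
\begin{equation}\label{pb}
\left\{\begin{aligned}
&-\frac{4(n-1)}{n-2}\Delta_gu+R_gu=0&&\text{in }M,\\
&\frac2{n-2}\frac{\de u}{\de\nu}+h_gu=Hu^{q}&&\text{on }\de M,
\end{aligned}\right.\qquad q:=\frac n{n-2},
\end{equation}
where $R_g$ and $h_g$ are the scalar and the mean curvature of $g$, and $\nu$ is the exterior unit normal. We deal with manifolds of \emph{positive type}, namely those which are conformal to a manifold with $R_g>0$ and $h_g=0$. We fix such a metric $g$. Then the second fundamental form $\pi$ of $\de M$ is trace-free, and a point is \emph{umbilic} exactly when $\pi$ vanishes there. An integration of \eqref{pb} gives the necessary condition
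\begin{equation}\label{nec}
\max_{\de M}H>0 .
\end{equation}

The variational treatment of \eqref{pb} goes back to Cherrier \cite{C}. When $H$ is constant a solution always exists, by the work of Escobar \cite{E1}, Marques \cite{M1,M2}, Almaraz \cite{A1} and Mayer \& Ndiaye \cite{MN}. For general $H$ the basic reference is Escobar \cite{E2}. On the Euclidean ball he found an obstruction of the type of Kazdan \& Warner \cite{KW}. On the other hand, in analogy with the theorem of Escobar \& Schoen \cite{ES} on closed three-manifolds, he proved that \eqref{nec} is also sufficient if $n=3$ and $M$ is not conformal to the ball. In higher dimensions his existence results require $H$ to be flat enough at a maximum point.

Much of the subsequent work concerns the ball: see Chang, Xu \& Yang \cite{CXY}, Escobar \& Garcia \cite{EG}, Djadli, Malchiodi \& Ould Ahmedou \cite{DMA} and Xu \& Zhang \cite{XZ}. The obstruction there comes from the non-compact conformal group, which no other compact manifold has. As far as we know, no function satisfying \eqref{nec} has been excluded on any other manifold of positive type. This leaves the following question.
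\begin{itemize}
\item[(Q)] \emph{On which manifolds of dimension $n\ge4$ is \eqref{nec} sufficient for the solvability of \eqref{pb}?}
\end{itemize}
We answer it completely.

\begin{theorem}\label{main}
Let $(M,g)$ be of positive type and $n\ge4$. The following are equivalent.
\begin{itemize}
\item[(i)] Problem \eqref{pb} has a positive solution for every $H\in C^\infty(\de M)$ satisfying \eqref{nec}.
\item[(ii)] $n=4$ and $\de M$ has no umbilic point.
\end{itemize}
\end{theorem}

That (ii) implies (i) follows from a test function computation in the manner of \cite{M2}. The substance of the theorem is the converse, which we prove in a stronger form.

\begin{theorem}\label{nonex}
Let $(M,g)$ be of positive type.
\begin{itemize}
\item[(i)] Assume that $n\ge5$, or that $n=4$ and each component of $\de M$ contains infinitely many umbilic points. Then there is a smooth function $H>0$ for which \eqref{pb} has no positive solution.
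\item[(ii)] Assume that $n=4$ and that $p\in\de M$ is umbilic. Then there is a smooth function $H\ge0$, with $H(p)=1$ and support in an arbitrarily small neighbourhood of $p$, for which \eqref{pb} has no positive solution.
\end{itemize}
\end{theorem}

\begin{remark}
An ellipsoid in $\R^4$ with semi-axes $a_1\le a_2\le a_3\le a_4$ has an umbilic point if and only if $a_2=a_3$. So on the solid ellipsoid \eqref{nec} is sufficient precisely when $a_2<a_3$. In $\R^n$, $n\ge5$, it is not sufficient on any smooth bounded convex domain.
\end{remark}

\begin{remark}
We do not know whether the function in Theorem \ref{nonex}-(ii) can always be taken strictly positive. This has no bearing on Theorem \ref{main}.
\end{remark}

The dichotomy can be read off the energy of the \emph{bubbles}
\begin{equation}\label{bubble}
U_\delta(x)=\Big(\frac{4\delta}{|x'|^2+(x_n+2\delta)^2}\Big)^{\frac{n-2}2},\qquad x=(x',x_n)\in\R^n_+,\quad\delta>0 .
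\end{equation}
By Li \& Zhu \cite{LZ}, these and their horizontal translates are all the positive solutions of \eqref{pb} on the flat half-space with $H=1$. If a bubble is placed at a maximum point $p$ of $H$, the function $H$ raises its energy by a multiple of $|\Delta H(p)|\delta^2$. The boundary lowers it by a multiple of $|\pi(p)|^2\delta^2$ if $n\ge5$, and of $|\pi(p)|^2\delta^2|\ln\delta|$ if $n=4$. Except in the presence of the logarithm, the first effect prevails when $H$ has a sharp peak. We therefore take $H$ with one peak of width $\e$ on each boundary component, and with positive Laplacian at the other critical points. Functions with a single critical point of negative Laplacian were used by Malchiodi \& Mayer \cite{MM} to get non-existence for the scalar curvature equation on the round sphere.

Of course we must rule out \emph{all} solutions. Their energy is not known to be bounded, and for the scalar curvature equation Chen \& Lin \cite{CL} showed that blow-up with infinite energy does occur in high dimensions. Moreover, if $\delta$ is the largest scale of concentration, the Pohozaev identity at a non-umbilic peak has a useful term of size $\delta^2$ and an error which a priori has size $\e\delta$. In the compactness theory for constant $H$, see Almaraz \cite{A2} and Kim, Musso \& Wei \cite{KMW}, this error is handled by expanding the solution around one bubble. Here the number of bubbles may be arbitrary.

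We proceed differently. The error is the integral of the trace-free Ricci tensor of the unknown metric against a fixed tensor, and we bound the former in a weighted $L^2$ norm (Lemma \ref{obata}). This estimate is a local version of the argument of Obata \cite{O} and Escobar \cite{E3}. The new point is that it holds for non-umbilic boundaries. It recovers the missing power of $\delta$ as soon as there are boundedly many concentration points in each dyadic annulus around the peak. To prove the latter we follow the scheme of isolated blow-up points of Schoen (see \cite{SZ,L}), where the same estimate again replaces the fine expansion of the solution.

Section \ref{sec-id} contains the integral identity and the $L^2$ estimate. In Section \ref{sec-one} we derive the conditions which $H$ has to satisfy at an isolated concentration point, and in Section \ref{sec-proof} we prove the two theorems. Standard estimates and the four-dimensional test function are deferred to the appendices.

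We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the solution and of the small parameters, and $a\approx b$ if $a\lesssim b\lesssim a$.

\section{The key integral estimate}\label{sec-id}

We work with the dilated metrics $g_\kappa=\kappa^{-2}g$, where $\kappa>0$ is small, and all geometric quantities refer to $g_\kappa$. By a \emph{solution} we mean a positive solution of \eqref{pb} for $g_\kappa$. If $z\in\de M$, then $x=(x',x_n)$ are Fermi coordinates at $z$, $B_r(z)=\{|x|<r\}$ and $\de'B_r(z)=B_r(z)\cap\de M$. Our sign convention is $\pi(X,Y)=\langle\nabla_X\nu,Y\rangle$.

Given a solution $u$, set
$$
v=u^{-\frac2{n-2}},\qquad d\mu=Hu^q\,d\sigma .
$$
Thus $v^{-2}g_\kappa$ is scalar flat, $\de_\nu v=-H$, and $v^{1-n}=u^{q+1}$, $v^{2-n}=u^2$. The problem is unchanged if lengths and $v$ are multiplied by the same constant, or if $v$ and $H$ are multiplied by the same constant. Denoting trace-free parts by $^\circ$, we put
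$$
E=\Big(\nabla^2v+\frac v{n-2}\Ric\Big)^{\circ},
$$
\begin{equation}\label{T}
T=v^{1-n}E=\frac1{n-2}\Big(-2u\nabla^2u+\frac{2n}{n-2}\,du\otimes du+u^2\Ric\Big)^\circ .
\end{equation}
The next lemma is a form of the Pohozaev identity of Schoen \cite{S}.

\begin{lemma}\label{poho}
If the vector field $X$ is tangent to $\de M$, then
\begin{equation}\label{kw}
\int_{\de M}v^{1-n}\,XH=-\int_M\langle T,\nabla X\rangle-\frac1{n-2}\int_{\de M}v^{2-n}\langle\pi,\nabla X\rangle .
\end{equation}
\end{lemma}

\begin{proof}
The Ricci tensor of $v^{-2}g_\kappa$ is $(n-2)v^{-1}E$. It is divergence free for that metric, which amounts to $\dv T=0$ for $g_\kappa$. On $\de M$ we have $\nabla^2v(X,\nu)=-XH-\pi(X,\nabla v)$. Since $\tr\pi=0$, the Codazzi equation gives $\Ric(X,\nu)=(\dv\pi)(X)$. Hence
$$
T(X,\nu)=-v^{1-n}XH+\frac1{n-2}\dv_{\de M}(v^{2-n}\pi)(X).
$$
We conclude by the divergence theorem, first on $M$ and then on $\de M$.
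\end{proof}

Near the boundary we extend $H$, $\nu$ and $\pi$ by parallel transport along normal geodesics.

\begin{lemma}\label{obata}
Let $z\in\de M$ and $s\le2$, and let $\|H\|_{C^2(\de'B_s(z))}\lesssim1$. For every smooth $\chi\ge0$ with compact support in $B_s(z)$,
\begin{equation}\label{ob}
\begin{aligned}
\int_M\chi^2v^{1-n}|E|^2\lesssim{}&\int_Mv^{1-n}\Big[\chi^2\big(1+v^2+|\pi|^2|\nabla v|^2\big)+|\nabla\chi|^2\big(1+|\nabla v|^2\big)\Big]\\
&+\int_{\de M}v^{2-n}\big(\chi^2+\chi|\nabla\chi|\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The field $X=\chi^2(\nabla v+H\nu)$ is tangent to $\de M$. The trace-free part of its full, non-symmetrized, covariant derivative is
\begin{equation}\label{dX}
(\nabla X)^\circ=\chi^2E+O(\chi F),\qquad F:=\chi(1+v)+|\nabla\chi|(1+|\nabla v|).
\end{equation}
We examine the three terms of \eqref{kw}. The left-hand side equals
$$
\frac1{n-2}\int_{\de M}v^{2-n}\dv_{\de M}(\chi^2\nabla H),
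$$
and is bounded by the last integral in \eqref{ob}. By \eqref{dX},
$$
\int_M\langle T,\nabla X\rangle=\int_M\chi^2v^{1-n}|E|^2+O\Big(\int_Mv^{1-n}\chi|E|F\Big).
$$
The third term contains second derivatives of $v$ on the boundary, so we move it to the interior. Let
$$
K^{abc}=v^{2-n}\big(\nu^a\pi^{bc}-\nu^b\pi^{ac}\big).
$$
This tensor is skew in $a,b$ and trace-free in $b,c$, and $\nu_aK^{abc}=v^{2-n}\pi^{bc}$. Therefore
$$
\int_{\de M}v^{2-n}\langle\pi,\nabla X\rangle=\int_M\nabla_aK^{abc}\,\nabla_bX_c+\int_MK^{abc}\,\nabla_a\nabla_bX_c .
$$
The first integrand only involves $(\nabla X)^\circ$, and the second one is $O(|K||\Rm||X|)$ by skew-symmetry. Since $|\nabla K|\lesssim v^{1-n}(|\pi||\nabla v|+v)$, the whole expression is bounded by a multiple of
$$
\int_Mv^{1-n}\Big[\chi\big(|\pi||\nabla v|+v\big)\big(\chi|E|+F\big)+\chi^2v|\pi|\big(1+|\nabla v|\big)\Big].
$$
Now Young's inequality gives \eqref{ob}.
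\end{proof}

\section{An isolated concentration point}\label{sec-one}

\begin{proposition}\label{balance}
Let $n\ge4$ and $\kappa_k\to0$, and let $u_k$ be solutions on $(M,g_{\kappa_k})$ with $H_k\ge0$. Let $z_k$ be a critical point of $u_k|_{\de M}$, such that $\ln H_k$ is bounded in $C^3(\de'B_1(z_k))$. Set $\delta_k=v_k(z_k)$. Suppose that, for some $r_k\le\frac12$,
$$
\delta_k/r_k\to0\qquad\text{and}\qquad v_k\gtrsim|x|\ \text{ in }B_{2r_k}(z_k),
$$
and that one of the following holds:
\begin{itemize}
\item[(a)] $r_k\gtrsim1$;
\item[(b)] $\mu_k\big(B_{Rr_k}(z_k)\setminus B_{r_k}(z_k)\big)\gtrsim\delta_k^{(n-2)/2}$ for some fixed $R$.
\end{itemize}
Then
\begin{equation}\label{bal1}
|\nabla H_k(z_k)|\lesssim\delta_k .
\end{equation}
If moreover $n\ge5$, or $|\pi(z_k)|\lesssim\kappa_k\delta_k$, then
\begin{equation}\label{bal2}
\limsup_{k\to\infty}\Delta_{\de M}H_k(z_k)\le0 .
\end{equation}
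\end{proposition}

\begin{proof}
It is enough to prove the conclusions along a subsequence. We drop the index $k$ and normalize $H(z)=1$.

\emph{Step 1: the profile.} By Lemma \ref{pot}-(iv), $u\lesssim u(z)$ in $B_r$. So $\delta^{(n-2)/2}u(\delta\,\cdot)$ converges in $C^2_{\rm loc}$ to a solution on the half-space, whose trace has a critical point at $0$ with value $1$. By \cite{LZ} the limit is $U_1$.

Fix a large constant $A$, and let $d$ be the largest number in $(0,r]$ such that $u\le AU_\delta$ in $B_d$. Then $d/\delta\to\infty$. By Lemma \ref{pot}-(iii),
\begin{equation}\label{vb}
v^{-1}\lesssim\frac\delta{(\delta+|x|)^2},\qquad|\nabla v|\lesssim\frac v{\delta+|x|}\qquad\text{in }B_d .
\end{equation}
The functions $(4\delta)^{-(n-2)/2}d^{n-2}u(d\,\cdot)$ converge, in $C^2_{\rm loc}$ of the closed unit half-ball minus the origin, to a harmonic function $\Gamma$ with zero Neumann datum.

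Split $\mu$ in the representation formula \eqref{green} into its parts inside and outside $B_d$. By dominated convergence, the first part has asymptotically the mass of $U_\delta^q\,dx'$ and concentrates at the origin. Hence
$$
\Gamma=|x|^{2-n}+b(x),
$$
where $b\ge0$ is regular at the origin and is the limit of the potential of the second part. If $d<r$, the Harnack inequality, whose constant does not depend on $A$, gives $\Gamma\ge2$ for $|x|=1$, and so $b(0)\ge1$. If $d=r$ and (b) holds, then $b(0)>0$ by \eqref{green}. In conclusion,
\begin{equation}\label{alt}
\text{either}\quad b(0)>0\quad\text{or}\quad d\gtrsim1 .
\end{equation}

\emph{Step 2: the size of $E$.} Put $\theta=(\delta/d)^{n-2}$. Let $L=1$ if $n\ge5$, and $L=1+\kappa^{-2}|\pi(z)|^2\ln(d/\delta)$ if $n=4$. We use Lemma \ref{obata} with a cut-off which equals $1$ in $B_{d/2}$ and is supported in $B_d$. By \eqref{vb} and $|\pi|\le|\pi(z)|+C\kappa^2|x|$, the terms without $\nabla\chi$ are $O(\delta L)$ and those with $\nabla\chi$ are $O(\theta/\delta)$. Thus
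\begin{equation}\label{Eb}
\int_{B_{d/2}}v^{1-n}|E|^2\lesssim\delta L+\frac\theta\delta .
\end{equation}
Let $\omega=|\pi(z)||x|+\kappa^2|x|^2$. Again by \eqref{vb},
$$
\int_{B_d}\omega^2v^{1-n}\lesssim\kappa^2\delta^3L,\qquad\int_{B_d}|x|^2v^{1-n}\lesssim\delta^3\ln\frac d\delta .
$$
Since $(\delta^2L+\theta)\ln(d/\delta)\to0$, the Cauchy--Schwarz inequality and \eqref{Eb} give
\begin{equation}\label{Tb}
\int_{B_{d/2}}\omega|T|\lesssim\kappa(\delta^2L+\theta),\qquad\int_{B_{d/2}}|x||T|\lesssim\delta .
\end{equation}

\emph{Step 3: translations.} Let $\zeta=\zeta_0(|x|/d)$, where $\zeta_0$ is a fixed cut-off, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Take $X=\zeta\,\de/\de x_i$, $i<n$, in \eqref{kw}. The left-hand side is $(a_0+o(1))\de_iH(z)+O(\delta)$, with $a_0>0$. On the right-hand side, the terms containing $\nabla\zeta$ are $O(\theta/d)$ by Step 1. The other ones are $O(\delta)$ by \eqref{lie}, \eqref{vb} and \eqref{Tb}. So
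\begin{equation}\label{tr}
|\nabla H(z)|\lesssim\delta+\theta/d .
\end{equation}

\emph{Step 4: dilations.} Now take $X=\zeta Z$, where $Z=\sum_ax_a\,\de/\de x_a$. We have
$$
ZH=\nabla H(z)\cdot x+\nabla^2H(z)(x,x)+O(|x|^3).
$$
By dominated convergence and the symmetry of $U_1$, the left-hand side of \eqref{kw} is
$$
a_1\Delta_{\de M}H(z)\,\delta^2+o\big(\delta|\nabla H(z)|+\delta^2\big),\qquad a_1>0 .
$$
By \eqref{tr}, the remainder is $o(\delta^2+\theta)$.

The tensor $T_\Gamma$ defined by \eqref{T} with $u=\Gamma$ and the flat metric is trace-free and divergence free, and $T_\Gamma(Z,\nu)=0$ on $\{x_n=0\}$. So the flux of $T_\Gamma(Z,\cdot)$ through the half-sphere $\{|x|=t\}$ does not depend on $t$. Letting $t\to0$, one finds that it equals $-2(n-1)|S^{n-1}_+|\,b(0)$. Since $T$ is quadratic in $u$, it follows that
$$
-\int_MT(Z,\nabla\zeta)=-\big(a_2b(0)+o(1)\big)\theta,\qquad a_2>0 .
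$$
The term $\int\zeta\langle T,\nabla Z\rangle$ is estimated by \eqref{lie} and \eqref{Tb}. The boundary term containing $\pi$ is $O(\kappa\delta^2+\kappa\theta)$ by \eqref{lie} and \eqref{vb}. Altogether,
\begin{equation}\label{dil}
a_1\Delta_{\de M}H(z)\,\delta^2+a_2b(0)\,\theta=o(\delta^2L+\theta).
\end{equation}

In both cases of \eqref{alt} we obtain $\theta\lesssim\delta^2L$: in the first one from \eqref{dil}, and in the second one because $n\ge4$. As $\delta L/d\to0$, \eqref{tr} gives \eqref{bal1}. Under the additional assumption $L$ is bounded, and \eqref{bal2} follows from \eqref{dil} and $b(0)\ge0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{nonex}}\label{sec-proof}

\subsection{The choice of $H$}

In case (i) of Theorem \ref{nonex} we fix a Morse function $\phi\ge0$ on $\de M$ with the following properties.
\begin{itemize}
\item It has exactly one local minimum point on each component of $\de M$. We call $P$ the set of these points.
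\item Near each $p\in P$ it is the squared distance from $p$ in $(\de M,g)$.
\item $\Delta_{\de M}\phi<0$ at all the other critical points.
\item If $n=4$, all its critical points are umbilic.
\end{itemize}
To find $\phi$, start from a Morse function with one local minimum, of value $0$, on each component \cite{Mi}. Then compose it with a diffeomorphism. In this way the critical points can be moved to prescribed positions, the function can be put in the required form near $P$, and a negative direction of the Hessian can be made dominant at the other critical points. We set $\psi=\phi/\e^2$.

In case (ii) we let $P=\{p\}$. In Fermi coordinates for $g_\e$ at $p$, we set $\psi=|x|^2/(1-|x|^2/100)$ for $|x|<10$, and $\psi=+\infty$ elsewhere.

In both cases we take
$$
H=e^{-\psi}\in C^\infty(\de M),
$$
and we suppose that $u$ is a solution on $(M,g_\e)$. We shall reach a contradiction if $\e$ is small.

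Fix a small $r_0>0$. From now on $|x|$ denotes the norm in the Fermi coordinates for $g_\e$ at the points of $P$, defined where $\e|x|\le r_0$. We extend it to $M$ so that $|x|\approx\dist(x,P)$. For $y\in\de M\setminus P$ with $H(y)>0$, and a small constant $c_0$, let
$$
\lambda(y)=\frac{c_0}{1+|\nabla\psi(y)|},\qquad\ell(y)=\min\{\lambda(y),c_0|y|\}.
$$
The definitions give directly
\begin{gather}
\lambda\approx\lambda(y)\quad\text{and}\quad\lambda^j|\nabla^j\psi|\lesssim1\quad\text{in }\de'B_{3\lambda(y)}(y),\quad j=1,2,3,\label{H1}\\
\lambda^{-n}H+|\nabla H|+|\nabla^2H|\lesssim e^{-c|x|^2},\label{H2}\\
-ZH\ge2|x|^2H\qquad\text{where }\e|x|\le r_0 .\label{H3}
\end{gather}

\subsection{Counting the concentration points}

\begin{lemma}\label{count}
Let $\e$ be small. For every $y$ as above there is a set $S(y)\subset\de'B_{\ell(y)}(y)$ of bounded cardinality such that
$$
v\gtrsim H(y)\min\{\ell(y),\dist(\cdot,S(y))\}\qquad\text{in }B_{\ell(y)/2}(y).
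$$
If $S(y)$ is not empty, then $|y|<\frac14$ and $\int_{\de'B_{\ell(y)}(y)}u^{q+1}\gtrsim1$.
\end{lemma}

\begin{proof}
We change the unit of length and multiply $H$ by a constant, so that $\lambda(y)$ and $H(y)$ become $1$. The ball $B_{\ell(y)}(y)$ becomes a ball $B$ of radius $\rho\le1$. By \eqref{H1}, $\ln H$ is bounded in $C^3(\de'B_3(y))$. The estimates below are proved by contradiction, along sequences of solutions and points with $\e\to0$.

\emph{Step 1: Proposition \ref{balance} cannot apply to a sequence of points $z\in B$ with $v(z)/\rho\to0$.}
Suppose it does. If $|y|\to0$, then $|\nabla H(z)|\gtrsim\rho$, against \eqref{bal1}. Otherwise, by \eqref{bal1}, $|\nabla\psi(z)|\to0$ in the metric $g_\e$, while $|z|\gtrsim1$. In case (ii) this is impossible. In case (i), $z$ approaches a critical point $p'\notin P$ of $\phi$. As $p'$ is non-degenerate, \eqref{bal1} gives $\dist(z,p')\lesssim v(z)$. If $n=4$ the point $p'$ is umbilic, so \eqref{bal2} holds in every dimension. But, in the metric $g_\e$,
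$$
H^{-1}\Delta_{\de M}H=|\nabla\psi|^2-\Delta_{\de M}\psi
$$
tends at $z$ to $-\Delta_{\de M}\phi(p')>0$, a contradiction.

\emph{Step 2: selection.} Let $t=\dist(\cdot,M\setminus B)$, and consider the critical points $z$ of $v|_{\de M}$ with $v(z)\le t(z)$. Among them, having chosen $z_1,\dots,z_j$, choose $z_{j+1}$ with the least value of $v$ subject to $\dist(z,z_i)\ge v(z)$ for all $i\le j$. The process stops and gives a finite set $\Sigma$, whose distinct points satisfy $\dist(z,z')\ge\max\{v(z),v(z')\}$. We claim that
\begin{equation}\label{sel}
v\gtrsim D_\Sigma:=\min\{t,\dist(\cdot,\Sigma)\}.
\end{equation}
Suppose that the maximum of $D_\Sigma/v$, attained at $\xi$, diverges. Rescale around $\xi$ by $v(\xi)$. The rescaled functions $u$ are locally bounded. The boundary stays at a bounded distance, because $v\gtrsim\dist(\cdot,\de M)$ in $B$ by Lemma \ref{pot}-(i),(ii). So the limit is a multiple of a bubble, and its trace has a strict maximum. Hence there is a critical point $z$ with $v(z)/D_\Sigma(z)\to0$, and the process had not stopped. This proves \eqref{sel}.

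\emph{Step 3: separation.} Suppose that $\Sigma$ has at least two points, and let $\sigma(z)=\dist(z,\Sigma\setminus\{z\})$. We claim that
\begin{equation}\label{sep}
\sigma(z)\gtrsim t(z)\qquad\text{for }z\in\Sigma .
\end{equation}
Suppose that the maximum of $t/\sigma$, attained at $z_0$, diverges, and put $\sigma_0=\sigma(z_0)$. For each fixed $R$, the points $z\in\Sigma\cap B_{R\sigma_0}(z_0)$ satisfy $\sigma(z)\ge(1-o(1))\sigma_0$. So $v\gtrsim\dist(\cdot,z)$ in $B_{\sigma_0/3}(z)$, by \eqref{sel}.

Assume first that, for each $R$, all these points have $v(z)\gtrsim\sigma_0$. By Lemma \ref{pot}-(iv), the functions $u$ rescaled by $\sigma_0$ are then locally bounded. Since $v(z_0)\le\sigma_0$, they converge to a multiple of a bubble. Its trace has two distinct critical points, which is absurd.

Hence, along a subsequence and for some $R$, there are distinct points $z,z'\in\Sigma\cap B_{R\sigma_0}(z_0)$ with $v(z)/\sigma_0\to0$ and $v(z)\le v(z')\lesssim\sigma_0$. By Lemma \ref{pot}-(iii),(iv), $u\approx u(z')$ in $B_{cv(z')}(z')$ for a small $c$. So this ball has $\mu$-measure $\gtrsim v(z)^{(n-2)/2}$. Then Proposition \ref{balance}-(b) applies at $z$ with $r=\sigma_0/6$, against Step 1. This proves \eqref{sep}.

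\emph{Step 4: conclusion.} By \eqref{sep}, the set $\Sigma'=\Sigma\cap B_{3\rho/4}(y)$ has bounded cardinality. Near each $z\in\Sigma'$ we have $u\approx u(z)$ in $B_{cv(z)}(z)$, and the integral of $u^{q+1}$ over the flat boundary of this ball is $\gtrsim1$. If $|y|<\frac14$ we take $S(y)=\Sigma'$.

If $|y|\ge\frac14$, then $\rho\gtrsim1$. Proposition \ref{balance}-(a) and Step 1 show that $v(z)\gtrsim1$ for all $z\in\Sigma'$. By \eqref{sel} and Lemma \ref{pot}-(iv), $v\gtrsim1$ in $B_{\rho/2}(y)$, and we take $S(y)=\emptyset$.
\end{proof}

\subsection{The largest scale of concentration}

Cover $\{x\in\de M:0<|x|\le4\}$ by balls $B_{\ell(y)/4}(y)$, using boundedly many for each dyadic annulus. Let $S$ be the union of the corresponding sets $S(y)$. Then $S\subset\{|x|\le\frac12\}$, and each dyadic annulus contains boundedly many points of $S$. We define
$$
D=\dist(\cdot,S\cup P),\qquad m=\mu(\de M),\qquad\delta=\max\Big\{m^{\frac2{n-2}},\ \sup_{s\in S}|s|\Big\}>0 .
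$$

\begin{proposition}\label{point}
If $\e$ is small, then $\delta\lesssim1$ and
\begin{gather}
v\gtrsim D\quad\text{and}\quad|\nabla v|\lesssim v/D\qquad\text{for }|x|\le2,\label{p1}\\
u\lesssim m|x|^{2-n}\qquad\text{for }|x|\ge\min\{2\delta,1\},\label{p2}\\
|T|\lesssim m^2|x|^{2-2n}\qquad\text{for }|x|\ge1 .\label{p3}
\end{gather}
Moreover, for some fixed $C$,
\begin{equation}\label{low}
\int_{\de M\cap\{|x|\le C\}}|x|^2Hu^{q+1}\gtrsim\delta^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $|x|\le3$. If $x_n\le c|x|$ with $c$ small, the bound $v\gtrsim D$ follows from Lemma \ref{count}. Otherwise it follows from Lemma \ref{pot}-(i),(ii). Lemma \ref{pot}-(iii) then gives the rest of \eqref{p1}, and also $u\lesssim mD^{2-n}$ for $|x|\le2$.

If $y\in\de M$, $|y|\ge\frac14$ and $H(y)>0$, then Lemma \ref{count}, \eqref{H1} and Lemma \ref{pot}-(iii) give $u(y)\lesssim m\lambda(y)^{2-n}$. By \eqref{H2},
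\begin{equation}\label{tail}
Hu^q\lesssim m^qe^{-c|x|^2}\qquad\text{on }\de M\cap\{|x|\ge\tfrac14\}.
\end{equation}
So half of the mass of $\mu$ lies in $\{|x|\le R\}$, where $R^2\approx\ln(2+m)$. By \eqref{green}, $u\gtrsim mR^{2-n}$ in $B_1(p)$ for some $p\in P$. Lemma \ref{pot}-(ii) yields $m\lesssim R^{n-2}$. Hence $m\lesssim1$ and $\delta\lesssim1$.

Now \eqref{green} and \eqref{tail} give $u\lesssim m|x|^{2-n}$ for $|x|\ge\frac12$. Since $D\gtrsim|x|$ for $|x|\ge2\delta$, this proves \eqref{p2}. Estimate \eqref{p3} follows from \eqref{T}, \eqref{H2} and Lemma \ref{pot}-(iii), used on balls of radius $c|x|$.

If $\delta=\sup_S|s|$, then \eqref{low} is a consequence of the last assertion of Lemma \ref{count}. Let then $m=\delta^{(n-2)/2}$. By Lemma \ref{pot}-(ii) and \eqref{p2}, for $R$ large,
$$
\mu(\{|x|\le\delta/R\})\lesssim mR^{-\frac{n-2}2},\qquad\mu(\{|x|\ge R\delta\})\lesssim\frac{m^q}{R\delta}=\frac mR .
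$$
So for a fixed $R$ the set $\{\delta/R\le|x|\le R\delta\}$ has $\mu$-measure at least $m/2$. By H\"older's inequality and $H\le1$, the integral of $Hu^{q+1}$ over this part of $\de M$ is $\gtrsim1$. This gives \eqref{low}.
\end{proof}

\begin{proposition}\label{error}
Let $\omega_0=|x|$ if $n\ge5$ and $\omega_0=|x|^2$ if $n=4$. Then
$$
\int_{\{|x|\le1\}}\omega_0|T|\lesssim\delta^2 .
$$
\end{proposition}

\begin{proof}
Since $S$ has boundedly many points in each dyadic annulus,
$$
\int_{\{r\le|x|\le2r\}}D^{1-n}+\int_{\de M\cap\{r\le|x|\le2r\}}D^{2-n}\lesssim r .
$$
We use this together with \eqref{p1} in the region $|x|\le\min\{2\delta,1\}$. Outside that region we use $v^{-1}\lesssim\delta|x|^{-2}$, which follows from \eqref{p2}, and $|\nabla v|\lesssim v/|x|$. Recall also that $|\pi|\lesssim|x|$ if $n=4$, because the points of $P$ are then umbilic. We obtain
$$
\int_{\{|x|\le2\}}v^{1-n}\big(1+v^2+|\pi|^2|\nabla v|^2\big)+\int_{\{1\le|x|\le2\}}v^{1-n}|\nabla v|^2+\int_{\de M\cap\{|x|\le2\}}v^{2-n}\lesssim\delta
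$$
and
$$
\int_{\{|x|\le1\}}\omega_0^2\,v^{1-n}\lesssim\delta^3 .
$$
By the first inequality and Lemma \ref{obata}, $\int_{\{|x|\le1\}}v^{1-n}|E|^2\lesssim\delta$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{nonex}: conclusion}

Near each point of $P$ let $X=\zeta_0(\e|x|/r_0)Z$, where $\zeta_0\ge0$ is the cut-off of Section \ref{sec-one}, and let $X=0$ elsewhere. By \eqref{H3} and \eqref{low},
\begin{equation}\label{fin}
-\int_{\de M}v^{1-n}XH\gtrsim\delta^2 .
\end{equation}
By \eqref{lie}, the trace-free part of $\mathcal L_Xg_\e$ is $O(\e\omega_0)$ for $|x|\le1$. It is $O(\e|x|)$ on all of $M$, and $O(\e^2|x|^2)$ on $\de M$. These two bounds hold also where the cut-off varies, since $\e|x|\approx1$ there. By Proposition \ref{error}, \eqref{p3} and $m^2\le\delta^{n-2}\lesssim\delta^2$,
$$
\Big|\int_M\langle T,\nabla X\rangle\Big|\lesssim\e\delta^2+\e m^2\int_1^\infty r^{2-n}\,dr\lesssim\e\delta^2 .
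$$
In the range of \eqref{p2} we have $u^2\lesssim\delta^2|x|^{-n}$. Using also \eqref{p1} and $|\pi|\lesssim\e$,
$$
\Big|\int_{\de M}v^{2-n}\langle\pi,\nabla X\rangle\Big|\lesssim\e^3\int_{\de M\cap\{\e|x|\le r_0\}}|x|^2u^2\lesssim\e^3\Big(\delta^3+\frac{\delta^2}\e\Big)\lesssim\e^2\delta^2 .
$$
Thus \eqref{kw} and \eqref{fin} give $\delta^2\lesssim\e\delta^2$, which is impossible for small $\e$. \qed

\subsection{Proof of Theorem \ref{main}: conclusion}

By Theorem \ref{nonex}, (i) implies (ii). For the converse let $n=4$, and set
$$
\mathcal E(\varphi)=\int_M\Big(|\nabla\varphi|^2+\frac16R_g\varphi^2\Big)+\int_{\de M}h_g\varphi^2 .
$$
Let $\mathcal S$ be the sharp constant in the trace inequality $\int_{\R^4_+}|\nabla\varphi|^2\ge\mathcal S\big(\int_{\R^3}|\varphi|^3\big)^{2/3}$, which is an equality for the bubbles. By the existence criterion of Cherrier and Escobar \cite{C,E2}, problem \eqref{pb} has a positive solution if some $\varphi$ satisfies $\int_{\de M}H|\varphi|^3>0$ and
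\begin{equation}\label{crit}
\mathcal E(\varphi)<\mathcal S\Big(\frac1{\max H}\int_{\de M}H|\varphi|^3\Big)^{2/3}.
\end{equation}
It remains to apply the following result, which is proved in Appendix \ref{app-test}.

\begin{proposition}\label{test}
Let $n=4$. If $H\in C^\infty(\de M)$ attains a positive maximum at a non-umbilic point, then such a function $\varphi$ exists.
\end{proposition}

\appendix

\section{Standard estimates}

In Fermi coordinates for $g_\kappa$ at $z\in\de M$, and for $\kappa|x|\le r_0$, one has $g_{an}=\delta_{an}$ and
$$
g_{ij}=\delta_{ij}-2\pi_{ij}(z)x_n+O(\kappa^2|x|^2),\qquad i,j<n .
$$
This expansion may be differentiated \cite{E1}. Moreover $|\pi|\lesssim\kappa$ and $|\nabla\pi|+|\Rm|\lesssim\kappa^2$. Consequently
\begin{equation}\label{lie}
|\mathcal L_Zg_\kappa-2g_\kappa|\lesssim|\pi(z)|x_n+\kappa^2|x|^2,\qquad|\mathcal L_{\de/\de x_i}g_\kappa|\lesssim\kappa^2|x|\quad(i<n).
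\end{equation}

Since $R_g>0$ and $h_g=0$, every solution can be written as
\begin{equation}\label{green}
u(x)=\int_{\de M}G(x,y)\,d\mu(y),\qquad G(x,y)\approx\dist(x,y)^{2-n},
\end{equation}
where $G$ is a fixed multiple of the Neumann Green function of the conformal Laplacian. The product $G(x,y)\dist(x,y)^{n-2}$ tends to a dimensional constant as $\kappa\dist(x,y)\to0$. By scaling, these facts are uniform in $\kappa$.

\begin{lemma}\label{pot}
Let $u$ be a solution on $(M,g_\kappa)$ with $H\ge0$, let $m=\mu(\de M)$, and let $\kappa r$ be small.
\begin{itemize}
\item[(i)] If $\dist(x,\de M)\gtrsim r$, then $u(x)\lesssim mr^{2-n}$, and $u(x)\lesssim u(\tilde x)$ whenever $\dist(x,\tilde x)\lesssim r$.
\item[(ii)] If $z\in\de M$ and $H\gtrsim1$ on $\de'B_r(z)$, then $\inf_{B_r(z)}u\lesssim r^{-\frac{n-2}2}$ and $\mu(B_r(z))\lesssim r^{\frac{n-2}2}$.
\item[(iii)] Let $x\in M$, and suppose that on the part of $\de M$ within distance $2r$ from $x$
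$$
r\,\sup\big(H+r|\nabla H|+r^2|\nabla^2H|\big)\lesssim\inf v .
$$
Then, within distance $r$ from $x$, we have $u\approx u(x)$, and the scale invariant $C^{2,1/2}$ norm of $u$ is $\lesssim u(x)$. Moreover $u(x)\lesssim mr^{2-n}$.
\item[(iv)] Let $z\in\de M$ and $r\le1$. If $\|H\|_{C^2(\de'B_{2r}(z))}\lesssim1$ and $v\gtrsim|x|$ in $B_{2r}(z)$, then $u\lesssim u(z)$ in $B_r(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{green}, since $\dist(\tilde x,y)\lesssim\dist(x,y)$ for $y\in\de M$. For (ii), let $\iota=\inf_{B_r(z)}u$. By \eqref{green}, $\iota\gtrsim r^{2-n}\mu(B_r(z))\gtrsim r\iota^q$, which gives both bounds.

In (iii), after rescaling to $r=1$, the function $u$ solves a linear Robin problem with bounded coefficients. We apply the Harnack inequality up to the boundary (see the appendix of \cite{HL}), then Schauder estimates, and finally (i). For (iv), by (iii) the values of $u$ on the half-sphere $\{|x|=t\}$ are comparable with $u(0,t)$, and $u(0,t)\lesssim u(z)$ by (i).
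\end{proof}

\section{Proof of Proposition \ref{test}}\label{app-test}

As in Marques \cite{M2}, we add to the bubble a correction which is linear in $\pi$. We include the computation because we need the size of the gain.

Let $p$ be the maximum point, with $H(p)=1$. Condition \eqref{crit} is conformally invariant. By \cite{M1}, we may therefore assume that $\det g=1+O(|x|^{10})$ in Fermi coordinates at $p$. Then $h_g=O(|x|^9)$, and $g=\exp(\gamma)$ with
$$
\gamma_{a4}=0,\qquad\tr\gamma=O(|x|^{10}),\qquad\gamma=-2x_4\pi+O(|x|^2),
$$
where $\pi=\pi(p)\ne0$ is trace-free. The scalar curvature is
$$
R_g=\de_i\de_j\gamma_{ij}-|\pi|^2+O(|x|).
$$

On the half-sphere $S^3_+$ let $f_1=\pi(x',x')$, $f_0=x_4f_1$ and $f=f_0+\tau f_1$, with $\tau$ to be chosen. We take
$$
\varphi=\chi\,(U+w),\qquad U=\frac\delta{|x'|^2+(x_4+\delta)^2},\qquad w=\eta\Big(\frac{|x|}\delta\Big)\frac\delta{|x|}f\Big(\frac x{|x|}\Big).
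$$
Here $\chi$ is a fixed radial cut-off, and $\eta$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The function $U$ is a multiple of a bubble, and $w$ has zero mean on the spheres $\{|x'|={\rm const},\ x_4={\rm const}\}$. Since $H=1+O(|x|^2)$, it follows that
\begin{equation}\label{den}
\int_{\de M}H|\varphi|^3=\int_{\R^3}U^3+O(\delta^2).
\end{equation}

In $\mathcal E(\varphi)$ the flat mixed term between $U$ and $w$ vanishes for the same reason. The term which is linear in $\gamma$ and quadratic in $U$ is, after an integration by parts in $x'$,
$$
\int\chi^2\gamma_{ij}\Big(\frac16\de_i\de_j(U^2)-\de_iU\de_jU\Big)+O(\delta^2)=O(\delta^2),
$$
because the bracket is a multiple of $\delta_{ij}$. Up to $O(\delta^2)$, the remaining terms are $\int_{\R^4_+}|\nabla U|^2$ and
$$
\int\chi^2\Big(2x_4^2|\pi\nabla'U|^2-\frac16|\pi|^2U^2+|\nabla w|^2-4x_4\,\pi_{ij}\,\de_i\de_jU\,w\Big).
$$
In this integral we may restrict to $|x|\ge2\delta$ and replace $U$ by $\delta|x|^{-2}$, with a further error $O(\delta^2)$. The averages $\langle\cdot\rangle$ over $S^3_+$ satisfy $\langle x_4^2|\pi x'|^2\rangle=|\pi|^2/24$ and $\langle f_0^2\rangle=|\pi|^2/96$. We get
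\begin{equation}\label{num}
\mathcal E(\varphi)=\int_{\R^4_+}|\nabla U|^2+|S^3_+|\,J(\tau)\,\delta^2|\ln\delta|+O(\delta^2),
\end{equation}
where
$$
J(\tau)=\frac16|\pi|^2+\big\langle|\nabla f|^2+f^2-32f_0f\big\rangle .
$$
The function $f_0$ vanishes on $\de S^3_+$ and satisfies $-\Delta f_0=15f_0$. Its exterior normal derivative is $-f_1$. Hence
$$
J(0)=\frac16|\pi|^2-16\langle f_0^2\rangle=0,\qquad J'(0)=-\frac2{|S^3_+|}\int_{\de S^3_+}f_1^2<0 .
$$
We fix a small $\tau>0$, so that $J(\tau)<0$. Then \eqref{den} and \eqref{num} give \eqref{crit} for $\delta$ small. \qed

\begin{thebibliography}{99}

\bibitem{A1} S.M. Almaraz, \emph{An existence theorem of conformal scalar flat metrics on manifolds with boundary}, Pacific J. Math. \textbf{248} (2010), 1--22.

\bibitem{A2} S.M. Almaraz, \emph{A compactness theorem for scalar-flat metrics on manifolds with boundary}, Calc. Var. Partial Differential Equations \textbf{41} (2011), 341--386.

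\bibitem{CXY} S.-Y.A. Chang, X. Xu, P. Yang, \emph{A perturbation result for prescribing mean curvature}, Math. Ann. \textbf{310} (1998), 473--496.

\bibitem{CL} C.-C. Chen, C.-S. Lin, \emph{Blowing up with infinite energy of conformal metrics on $S^n$}, Comm. Partial Differential Equations \textbf{24} (1999), 785--799.

\bibitem{C} P. Cherrier, \emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes}, J. Funct. Anal. \textbf{57} (1984), 154--206.

\bibitem{DMA} Z. Djadli, A. Malchiodi, M. Ould Ahmedou, \emph{The prescribed boundary mean curvature problem on $B^4$}, J. Differential Equations \textbf{206} (2004), 373--398.

\bibitem{E3} J.F. Escobar, \emph{Uniqueness theorems on conformal deformation of metrics, Sobolev inequalities, and an eigenvalue estimate}, Comm. Pure Appl. Math. \textbf{43} (1990), 857--883.

\bibitem{E1} J.F. Escobar, \emph{Conformal deformation of a Riemannian metric to a scalar flat metric with constant mean curvature on the boundary}, Ann. of Math. \textbf{136} (1992), 1--50.

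\bibitem{E2} J.F. Escobar, \emph{Conformal metrics with prescribed mean curvature on the boundary}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 559--592.

\bibitem{EG} J.F. Escobar, G. Garcia, \emph{Conformal metrics on the ball with zero scalar curvature and prescribed mean curvature on the boundary}, J. Funct. Anal. \textbf{211} (2004), 71--152.

\bibitem{ES} J.F. Escobar, R. Schoen, \emph{Conformal metrics with prescribed scalar curvature}, Invent. Math. \textbf{86} (1986), 243--254.

\bibitem{HL} Z.-C. Han, Y.Y. Li, \emph{The Yamabe problem on manifolds with boundary: existence and compactness results}, Duke Math. J. \textbf{99} (1999), 489--542.

\bibitem{KW} J.L. Kazdan, F.W. Warner, \emph{Scalar curvature and conformal deformation of Riemannian structure}, J. Differential Geom. \textbf{10} (1975), 113--134.

\bibitem{KMW} S. Kim, M. Musso, J. Wei, \emph{Compactness of scalar-flat conformal metrics on low-dimensional manifolds with constant mean curvature on boundary}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{38} (2021), 1763--1793.

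\bibitem{L} Y.Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part I}, J. Differential Equations \textbf{120} (1995), 319--410.

\bibitem{LZ} Y.Y. Li, M. Zhu, \emph{Uniqueness theorems through the method of moving spheres}, Duke Math. J. \textbf{80} (1995), 383--417.

\bibitem{MM} A. Malchiodi, M. Mayer, \emph{Prescribing Morse scalar curvatures: pinching and Morse theory}, Comm. Pure Appl. Math. \textbf{76} (2023), 406--450.

\bibitem{M1} F.C. Marques, \emph{Existence results for the Yamabe problem on manifolds with boundary}, Indiana Univ. Math. J. \textbf{54} (2005), 1599--1620.

\bibitem{M2} F.C. Marques, \emph{Conformal deformations to scalar-flat metrics with constant mean curvature on the boundary}, Comm. Anal. Geom. \textbf{15} (2007), 381--405.

\bibitem{MN} M. Mayer, C.B. Ndiaye, \emph{Barycenter technique and the Riemann mapping problem of Cherrier--Escobar}, J. Differential Geom. \textbf{107} (2017), 519--560.

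\bibitem{Mi} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{O} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

\bibitem{S} R. Schoen, \emph{The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl. Math. \textbf{41} (1988), 317--392.

\bibitem{SZ} R. Schoen, D. Zhang, \emph{Prescribed scalar curvature on the $n$-sphere}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 1--25.

\bibitem{XZ} X. Xu, H. Zhang, \emph{Conformal metrics on the unit ball with prescribed mean curvature}, Math. Ann. \textbf{365} (2016), 497--557.

\end{thebibliography}
\end{document}
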